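\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Hit}{\operatorname{Hit}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hyp}{\mathbb{H}^2}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Oriented smoothing and degenerations of Hitchin representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of Skora's theorem in every rank $n$. A limit of rescaled logarithmic spectral radii of representations of a closed surface group into $\SL_n(\C)$ is also a limit of $\SL_n(\R)$ Hitchin representations if and only if it satisfies the two {\em oriented smoothing} inequalities. When $n$ is allowed to grow, every non-negative homogeneous class function satisfying these inequalities is such a limit, for instance the marked length spectrum of any non-reversible Finsler metric. We deduce a characterization of the closure of the rescaled Hitchin cross ratios, which answers the projective form of a question of Labourie, and we give a cross ratio outside this closure. The proof uses valuations compatible with the Goldman bracket.
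\end{abstract}

\maketitle

\section{Introduction}
We determine the {\em limits of Hitchin representations} by means of crossings of curves, trace identities and the Goldman bracket.

\subsection{Background and motivation}
Let $S$ be a closed oriented surface of genus $g\geq2$ and let $\Gamma=\pi_1(S)$. For $\rho:\Gamma\to\SL_n(\C)$, let $\ell_\rho(\gamma)$ be the logarithm of the spectral radius of $\rho(\gamma)$. Let $\Hit_n$ be the Hitchin component \cite{H92}, whose elements we lift to $\SL_n(\R)$. For $n\geq 3$, the numbers $\ell_\rho(\gamma)$ and $\ell_\rho(\gamma^{-1})$ are different in general.

Let $\Lambda_n$ be the set of functions $\Gamma\to\R$ that are pointwise limits
\[\lim_{j}\ \ell_{\rho_j}/s_j,\qquad \rho_j:\Gamma\to\SL_n(\C),\quad s_j\to+\infty,\]
and let $\Lambda_n^+$ be the subset obtained with $\rho_j\in\Hit_n$. Both sets are closed under pointwise convergence. The elements of $\Lambda_n$ are length spectra of actions on Euclidean buildings \cite{P12}. The non-zero elements of $\Lambda_n^+$, up to scale, form the boundary of the {\em spectral radius compactification} of $\Hit_n$. We consider two questions.

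The first is to recognize $\Lambda_n^+$ inside $\Lambda_n$. For $n=2$, this asks which actions on real trees are dual to measured laminations. Skora \cite{Sk90,Sk96} answered it, and Mart\'inez-Granado and Thurston \cite{MGT26} recently reproved his criterion by smoothing crossings of curves. For $n=3$, the limits of cubic differential rays were computed by Loftin--Tamburelli--Wolf \cite{LTW22} and Reid \cite{R23}. They are Finsler metrics with triangular unit balls. For general $n$, Reid \cite{R25} found necessary conditions by tropicalizing Labourie's determinant relations. To our knowledge, no necessary and sufficient condition was available in general rank.

The second question concerns $n\to\infty$. Labourie \cite{L07} embedded all Hitchin components in one space of cross ratios, and in a character variety for an infinite dimensional group. He asked for a characterization of the closure of their union, and whether it contains the negatively curved metrics. Labourie and Wentworth \cite{LW18} record a simpler version, due to Mirzakhani: are the Hitchin currents dense among geodesic currents?

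\subsection{The main result}
Fix a hyperbolic metric on $S$. A non-trivial $\gamma\in\Gamma$ has a translation length $|\gamma|$ and an axis from $\gamma^-$ to $\gamma^+$ in the circle $\partial\Gamma$. Two non-commuting elements $\alpha,\beta$ {\em cross} if their axes meet. They are {\em parallel} if their axes are disjoint and $\{\alpha^+,\beta^+\}$ does not separate $\{\alpha^-,\beta^-\}$.

\begin{defn}{\sc[length function]}
A function $\ell:\Gamma\to\R$ is {\em stable} if it is conjugation invariant and $\ell(\gamma^m)=m\ell(\gamma)$ for $m\geq0$. A {\em length function} is a stable function $\ell\geq0$ such that
\begin{align}
\ell(\alpha\beta)&\leq\ell(\alpha)+\ell(\beta)\quad\text{if $\alpha,\beta$ cross},\tag{S1}\\
\ell(\alpha\beta)&\geq\ell(\alpha)+\ell(\beta)\quad\text{if $\alpha,\beta$ are parallel}.\tag{S2}
\end{align}
The length functions form a closed convex cone $\cL$.
\end{defn}

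These are the oriented smoothing axioms of \cite{MGT26}. We do not assume that $\ell(\gamma)=\ell(\gamma^{-1})$.

\begin{thm}{\sc[Main result]}\label{thm:main}
For every $n\geq2$, we have $\Lambda_n^+=\Lambda_n\cap\cL$.

More generally, let $\ell\in\cL$ and $\ell'\in\Lambda_n$ with $\ell'\leq\ell$. Then there is $\ell''\in\Lambda_n^+$ such that $\ell''\leq\ell$, and $\ell''(\gamma)=\ell(\gamma)$ whenever $\ell'(\gamma)=\ell(\gamma)$.
\end{thm}

For example, adding a trivial summand now gives $\Lambda_n^+\subset\Lambda_{n+1}^+$, although it does not send $\Hit_n$ to $\Hit_{n+1}$.

The proof has three steps. First, we filter the algebra of trace functions by $\ell$. After a small perturbation the filtration is finitely generated (Proposition \ref{prop:decomp}), which is the most technical point. Second, by (S1) the Goldman bracket almost respects the filtration, and so it almost respects its Rees valuations (Proposition \ref{prop:main}). Third, such a valuation is almost monomial in any log-canonical coordinates. The coordinates of Sun, Wienhard and Zhang \cite{SWZ20,SZ17} then turn it into a ray in $\Hit_n$.

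For $\SL_2$, March\'e and Simon \cite{MS21} studied measured laminations as valuations, and their relation with the Goldman bracket. Valuations compatible with a Poisson bracket are studied in general in \cite{HTWZ23}.

\subsection{From rank $n$ to all ranks}
In large rank, representations induced from finite covers provide enough functions $\ell'$.

\begin{thm}\label{thm:all}
For a function $\ell:\Gamma\to\R$, the following are equivalent.
\begin{enumerate}
\item $\ell$ is a length function.
\item $\ell$ is a pointwise limit of functions $\ell_\rho/s$, with $s>0$ and $\rho$ Hitchin of any rank.
\item There are $\rho_n\in\Hit_n$ and $s_n>0$ such that
\[\lim_{n\to\infty}\ \sup_{\gamma\neq1}\frac{\left|\ell_{\rho_n}(\gamma)/s_n-\ell(\gamma)\right|}{|\gamma|}=0.\]
\end{enumerate}
\end{thm}

For a Finsler metric $F$ on $S$, let $\ell_F(\gamma)$ be the infimal length of an oriented loop in the class $\gamma$. It is a length function (Lemma \ref{lem:finsler}), and it is comparable to $|\gamma|$.

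\begin{cor}
Let $F$ be a Finsler metric on $S$, with no assumption of reversibility or on the curvature, and let $\eps>0$. For all large $n$, there are $\rho\in\Hit_n$ and $s>0$ with $(1-\eps)\ell_F\leq\ell_\rho/s\leq(1+\eps)\ell_F$ on $\Gamma$.
\end{cor}

The intersection function of a geodesic current is also a length function \cite{MGT26}. So the symmetric case of Theorem \ref{thm:all} answers Mirzakhani's question positively.

\subsection{From length functions to cross ratios}
We write cross ratios additively. A {\em potential} of a cross ratio $B$ is a stable function whose defect $\ell(\alpha\beta)-\ell(\alpha)-\ell(\beta)$ is given by $B$ (Definition \ref{defn:cr}).

\begin{thm}\label{thm:cr}
A cross ratio is a locally uniform limit of rescaled Hitchin cross ratios if and only if it has a non-negative potential. There is a locally H\"older cross ratio that is not such a limit, even pointwise.
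\end{thm}

\subsection{Summary, further development}
In fixed rank, smoothing is the only obstruction for a degeneration to be Hitchin. Over all ranks, the only obstruction for a cross ratio is the sign of its potentials. Two points are not settled here.
\begin{enumerate}
\item We read Labourie's question up to scale, and in the topology of cross ratios. We do not treat the topology of his infinite dimensional character variety.
\item Theorem \ref{thm:main} starts from a function in $\Lambda_n$. It does not decide whether Reid's tropical relations suffice without this hypothesis, which is asked in \cite{R25}.
\end{enumerate}

\section{Length functions}
In this section we give the examples, then the estimates that all length functions satisfy.

\subsection{Hitchin representations and Finsler metrics}
Two non-trivial elements of $\Gamma$ with a common fixed point commute. For non-commuting $\alpha,\beta$, lifted to $\SL_2(\R)$ with positive traces, we have
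\begin{equation}\label{eq:hyp}
\tr(\alpha\beta^{\pm1})=2\cosh\tfrac{|\alpha|}2\cosh\tfrac{|\beta|}2\pm2\kappa\sinh\tfrac{|\alpha|}2\sinh\tfrac{|\beta|}2,
\end{equation}
where $|\kappa|<1$ if they cross, $\kappa>1$ if they are parallel, and $\kappa<-1$ otherwise. Hence $|\cdot|\in\cL$. Moreover, $\alpha,\beta$ cross if and only if $\tr[\alpha,\beta]<2$; see \cite{G09}. In particular,
\begin{equation}\label{eq:nielsen}
\alpha\text{ crosses }\beta\iff\alpha\text{ crosses }\alpha^k\beta\qquad(k\in\mathbb Z).
\end{equation}
Let $b_0(x,y,z,t)=\frac{(x-y)(z-t)}{(x-t)(z-y)}$ be the classical cross ratio on $\partial\Gamma$.

\begin{defn}{\sc[cross ratio, potential]}\label{defn:cr}
A {\em cross ratio} is a continuous $\Gamma$-invariant real function $B$ on $\{(x,y,z,t)\in(\partial\Gamma)^4:\{x,z\}\cap\{y,t\}=\emptyset\}$ which has the sign of $\log b_0$ wherever $b_0>0$, and satisfies
\[B(x,y,z,t)=B(x,y,w,t)+B(w,y,z,t)=B(x,y,z,w)+B(x,w,z,t).\]
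A {\em potential} of $B$ is a stable function $\ell$ such that, for all non-commuting $\alpha,\beta$,
\[\ell(\alpha\beta)-\ell(\alpha)-\ell(\beta)=B(Q(\alpha,\beta)),\qquad Q(\alpha,\beta):=\big((\beta\alpha)^+,\alpha^-,(\alpha\beta)^+,\beta^-\big).\]
\end{defn}
The four points of $Q(\alpha,\beta)$ are distinct. Convergence of cross ratios will refer to quadruples of distinct points.

A strict cross ratio $b$ in the sense of \cite{L07} takes the values $0$ and $1$ exactly where $b_0$ does. By continuity, $\log|b|$ is a cross ratio in our sense. A Hitchin representation $\rho$ has a limit curve $\xi$ in projective space, with osculating hyperplanes $\xi^*$, and Labourie \cite{L06,L07} proved that
\[b_\rho(x,y,z,t)=\frac{\langle\xi(x),\xi^*(y)\rangle\langle\xi(z),\xi^*(t)\rangle}{\langle\xi(z),\xi^*(y)\rangle\langle\xi(x),\xi^*(t)\rangle}\]
is a strict cross ratio. We call $B_\rho=\log|b_\rho|$ a {\em Hitchin cross ratio}. The next lemma is close to statements in \cite{R25,MGT26}.

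\begin{lem}\label{lem:hitchin}
For $\rho\in\Hit_n$, the function $\ell_\rho$ is a potential of $B_\rho$. A non-negative potential of any cross ratio is a length function. Hence $\ell_\rho\in\cL$ and $\Lambda_n^+\subset\cL$.
\end{lem}
\begin{proof}
Let $\lambda(\gamma)$ be the eigenvalue of $\rho(\gamma)$ of largest modulus. A covector $\theta_\gamma$ representing $\xi^*(\gamma^-)$ satisfies $\theta_\gamma\circ\rho(\gamma)=\lambda(\gamma)\theta_\gamma$. Let $e$ span $\xi((\alpha\beta)^+)$, so that $e'=\rho(\beta)e$ spans $\xi((\beta\alpha)^+)$. Then $\theta_\beta(e')=\lambda(\beta)\theta_\beta(e)$ and $\lambda(\alpha)\theta_\alpha(e')=\lambda(\alpha\beta)\theta_\alpha(e)$. Thus
\[b_\rho(Q(\alpha,\beta))=\frac{\lambda(\alpha\beta)}{\lambda(\alpha)\lambda(\beta)},\]
which is the first claim. Apply this to the fixed hyperbolic structure. By \eqref{eq:hyp}, the number $b_0(Q(\alpha,\beta))$ lies in $(0,1)$ if $\alpha,\beta$ cross, and exceeds $1$ if they are parallel. This gives the second claim.
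\end{proof}

\begin{lem}\label{lem:finsler}
For any Finsler metric $F$, we have $\ell_F\in\cL$.
\end{lem}
\begin{proof}
Take a generic loop of degree $m\geq 1$ in the annulus $\Hyp/\langle\gamma\rangle$ and smooth all its crossings, respecting the orientation. We obtain simple loops, at least $m$ of which have degree one. This gives stability. If $\alpha,\beta$ cross, the invariant lifts of any two loops representing them meet, which gives (S1).

Let $\alpha,\beta$ be parallel, and let $c:\R\to\Hyp$ satisfy $c(t+1)=\alpha\beta c(t)$. For (S2) it suffices to solve $c(t)=\alpha c(s)$ with $s<t<s+1$, since this cuts the loop $c$ into loops in the classes $\alpha$ and $\beta$.

Suppose first that $c$ is the axis of $\alpha\beta$. Write $\alpha=r_1r_0$ and $\beta=r_0r_2$, where $r_i$ is the reflection in a line $L_i$ and $L_0$ is the common perpendicular of the axes of $\alpha$ and $\beta$. As these are parallel, $L_0$ separates $L_2$ from $L_1$. The axis of $\alpha\beta=r_1r_2$ meets $L_2,L_0,L_1$ in this order. If $c(s)\in L_0$, then $\alpha c(s)=r_1c(s)$ lies on it strictly between $c(s)$ and $c(s+1)$. This solution is unique and transverse.

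For general $c$, use an equivariant homotopy to the axis. No solution has $t=s$ or $t=s+1$, because $\Gamma$ acts freely. The solutions stay bounded, because $c$ and $\alpha c$ have no common endpoint. By invariance of the degree, a solution persists.
\end{proof}

\subsection{Semigroups}
For disjoint closed arcs $J,I\subset\partial\Gamma$, let
\[\Sigma(J,I)=\{\gamma\in\Gamma:\gamma(\partial\Gamma\setminus J)\subset I\}.\]
Its elements are non-trivial, with $\gamma^-\in J$ and $\gamma^+\in I$. If $I'\cap J=\emptyset$, then $\Sigma(J,I)\Sigma(J',I')\subset\Sigma(J',I)$. So $\Sigma(J,I)$ is a semigroup. Two of its elements cross, are parallel, or are positive powers of one element.

\begin{lem}\label{lem:quasi}
Given $J,I$, there is $\eta\in\Gamma$ such that, for all $\ell\in\cL$ and $\alpha,\beta\in\Sigma(J,I)$,
\[|\ell(\alpha\beta)-\ell(\alpha)-\ell(\beta)|\leq C:=4\big(\ell(\eta)+\ell(\eta^{-1})\big).\]
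\end{lem}
\begin{proof}
Let $U^\pm$ be the components of $\partial\Gamma\setminus(I\cup J)$. Choose $\eta$ with $\eta^\pm\in U^\pm$ and $\eta^{\pm1}(I\cup J)\subset U^\pm$. It crosses every $w\in\Sigma(J,I)$. By \eqref{eq:nielsen} and (S1), we get $|\ell(\eta^{\pm1}w)-\ell(w)|\leq C/4$. Both $\beta\eta\alpha$ and $\alpha\beta$ lie in $\Sigma(J,I)$, so conjugation invariance gives
\[|\ell(\eta\alpha\eta^{\pm1}\beta)-\ell(\alpha\beta)|\leq C/2.\]
The points $\beta^-,\eta\alpha^-,\eta\alpha^+,\beta^+$ are in cyclic order, so $\eta\alpha\eta^{-1}$ is parallel to $\beta$. By (S2), $\ell(\alpha)+\ell(\beta)\leq\ell(\alpha\beta)+C/2$.

The element $\eta\alpha\eta\in\Sigma(\eta^{-1}J,\eta I)$ crosses $\beta$, and $\ell(\eta\alpha\eta)=\ell(\eta^2\alpha)\leq\ell(\alpha)+C/2$. By (S1), $\ell(\alpha\beta)\leq\ell(\alpha)+\ell(\beta)+C$.
\end{proof}

We denote by $(p,q)$ the geodesic from $p$ to $q$.

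\begin{lem}\label{lem:rec}
Let $\delta_j\in\Gamma$ be pairwise non-conjugate. After passing to a subsequence and conjugating each term, there is a geodesic $(p,q)$ such that:
\begin{enumerate}
\item $\delta_j\to q$ locally uniformly on $\partial\Gamma\setminus\{p\}$;
\item for each $\Gamma$-translate $(p',q')$ of $(p,q)$, there are distinct $h_k\in\Gamma$ with $h_k^{-1}(p,q)\to(p',q')$ and $h_k\to q$ locally uniformly on $\partial\Gamma\setminus\{p'\}$;
\item either $(p,q)$ is an axis, or both $p$ and $q$ have trivial stabilizer.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that the closed orbits of the $\delta_j$ converge in $T^1S$ for the Hausdorff topology. The limit contains a minimal set of the geodesic flow. Let $(p,q)$ lift one of its orbits, and conjugate so that the axes of the $\delta_j$ tend to $(p,q)$. Since $|\delta_j|\to\infty$, we get (1). The orbit is recurrent, which gives (2). If it is asymptotic to a closed orbit, it is closed by minimality, which gives (3).
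\end{proof}

\begin{prop}\label{prop:unif}
If $\ell_j\to\ell$ pointwise in $\cL$, then $\sup_{\gamma\neq1}|\ell_j(\gamma)-\ell(\gamma)|/|\gamma|\to0$.
\end{prop}
\begin{proof}
Choose finitely many pairs $(J,I)$ such that every geodesic has a translate going from the interior of $J$ to the interior of $I$ for one of them. By Lemma \ref{lem:quasi}, one constant $C$ works for all these pairs and for $\ell$, $|\cdot|$ and all $\ell_j$. Let $0<\eps<1$ and $R=(3C+1)/\eps$.

All but finitely many conjugacy classes contain a product $\alpha\beta$ with $\alpha,\beta$ in one of these semigroups and $|\alpha|,|\beta|\geq R$. Otherwise, apply Lemma \ref{lem:rec} to a sequence of exceptions, with $(p,q)$ interior to $J\times I$. Take $\alpha=h_k$ for $(p',q')=(p,q)$ and $k$ large, then $\beta=h_k^{-1}\delta_j$ for $j$ large. This is a contradiction.

For such a product we have $|\alpha|,|\beta|<|\alpha\beta|$, and the function $G=|\ell_j-\ell|-\eps|\cdot|+3C$ satisfies $G(\alpha\beta)\leq G(\alpha)+G(\beta)$. For large $j$, we have $G\leq0$ on the exceptional classes of length at least $R$. By induction, $G\leq0$ on all classes of length at least $R$. Only finitely many classes remain.
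\end{proof}

\section{Trace functions and Bonahon--Dreyer coordinates}
Fix $n\geq 2$. The variety $\operatorname{Hom}(\Gamma,\SL_n(\C))$ is irreducible \cite{RBC96}. Let $A$ be its ring of regular invariant functions. It is a domain of dimension $d=(2g-2)(n^2-1)$, generated by the functions $t_\gamma(\rho)=\tr\rho(\gamma)$ \cite{P76}. Let $\cK$ be its field of fractions. The Goldman bracket \cite{G84,G86}, suitably normalized, is
\begin{equation}\label{eq:goldman}
\{t_\alpha,t_\beta\}=\sum_p\pm\Big(t_{\alpha_p\beta_p}-\frac1n t_\alpha t_\beta\Big),
\end{equation}
where $p$ runs over the intersection points of two transverse representatives. Taking these to be geodesics, slightly perturbed if necessary, each $(\alpha_p,\beta_p)$ is a crossing pair of conjugates of $\alpha$ and $\beta$. The bracket extends uniquely to any algebraic extension of $\cK$.

Fix a continuous lift of $\Hit_n$ to $\SL_n(\R)$. It is totally real of dimension $d$ in the smooth part of the character variety, hence Zariski dense. So $\cK$ embeds in the field of fractions of the ring of complex valued real analytic functions on $\Hit_n$, compatibly with the brackets.

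Let $c\in\Gamma$ represent a non-separating simple closed geodesic. On $\Hit_n$, the eigenvalues $\lambda_1,\dots,\lambda_n$ of $\rho(c)$ are real, of one sign, and ordered by strictly decreasing modulus. Choose an ideal triangulation of $S$ whose only closed edge is $c$, and a bridge across $c$, that is, a lifted triangle on each side of the axis sharing a vertex with it. Sun, Wienhard and Zhang \cite{SWZ20} modify the parameters of Bonahon and Dreyer \cite{BD14} and use the following invariants of the flag curve of $\rho$.
\begin{itemize}
\item The triple ratios of each triangle.
\item The double ratios across each isolated edge.
\item The double ratios formed by the flags at $c^\pm$ and one line on each side of $c$. This line is obtained from the line at a vertex of the bridge triangle on that side. One applies the unipotent map that fixes the flag at the shared vertex and sends the flag at the third vertex to the flag at the other end of $c$.
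\end{itemize}
With suitable signs, these are positive functions on $\Hit_n$. Let $x_1,\dots,x_d$ be a basis of the multiplicative group that they generate.

\begin{thm}{\sc[\cite{BD14}, {\cite[Theorem 1.1]{SWZ20}}, {\cite[Theorem 1.1]{SZ17}}]}\label{thm:coor}
We have $\lambda_k/\lambda_{k+1}=x^{m_k}$ for some $m_k\in\mathbb Z^d$. The map $\log x$ is a real analytic diffeomorphism from $\Hit_n$ onto the cone
\[\mathcal C=\{a\in\R^d:\langle m_k,a\rangle>0\text{ for }1\leq k\leq n-1\}.\]
Moreover, $\{x_i,x_j\}=\omega_{ij}x_ix_j$ for a constant invertible matrix $(\omega_{ij})$.
\end{thm}

\begin{lem}\label{lem:rational}
For every $\gamma$, we have $t_\gamma^n\in\C(x_1,\dots,x_d)$. Consequently, the $x_i$ are algebraic over $\cK$.
\end{lem}
\begin{proof}
Call an object {\em rational} if it is defined over $\C(x_1,\dots,x_d)$. The group $\operatorname{PGL}_n$ acts simply transitively on generic triples made of two flags and a line, which we call frames. A projective map between two rational frames is rational.

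Let $P$ be a component of the complement of the lifts of $c$ in $\Hyp$. Normalize the flag curve so that a frame taken from a triangle of $P$ is constant. By \cite[Section 9]{FG06}, a frame and the triple ratios determine the third flag rationally, and a frame and the double ratios determine the line across an edge rationally. So the flags at all vertices of $P$ are rational, and so is the projective holonomy of the stabilizer of $P$. The holonomy of a boundary leaf of $P$ has distinct eigenvalues with rational ratios. Thus the flags at both ends of this leaf are rational.

Let $P'$ be the component across this leaf, with its own normalization. The two end flags and the line on the side of $P'$ are rational in the normalization of $P'$. By the double ratios along $c$, they are also rational in that of $P$. They form a frame, so the two normalizations differ by a rational map. By induction, the flags at all vertices are rational in one normalization. Hence $\rho(\gamma)$ is projectively equal to a rational matrix $M$, and $t_\gamma^n=(\tr M)^n/\det M$. The last claim follows by comparing transcendence degrees.
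\end{proof}

\begin{lem}\label{lem:galois}
The Galois group of $\cK(\lambda_1,\dots,\lambda_n)$ over $\cK$ is the symmetric group $\mathfrak S_n$.
\end{lem}
\begin{proof}
Let $U$ be the smooth irreducible variety of irreducible representations for which $\rho(c)$ has distinct eigenvalues. The orderings of these eigenvalues form an \'etale $\mathfrak S_n$-cover $\widehat U\to U$. Take standard generators $a_i,b_i$ of $\Gamma$ with $a_1=c$, and consider the locus where all $\rho(b_i)=1$. It is non-empty since $g\geq2$. Its preimage in $\widehat U$ is Zariski open in $(\SL_n/T)\times T\times\SL_n^{g-1}$, where $T$ is the diagonal torus, so it is connected. Hence $\widehat U$ is connected. The Galois group is therefore $\mathfrak S_n$ over $\C(U)$, and a fortiori over $\cK$.
\end{proof}

From now on, $L$ is a fixed finite Galois extension of $\cK$ containing the $x_i$ and the $\lambda_k$.

\section{Decomposition of traces}
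We show that the trace of a long curve can be expressed through shorter curves at an arbitrarily small cost in $\ell$.

\begin{prop}\label{prop:decomp}
Let $\ell\in\cL$ and $\eps>0$. For all but finitely many conjugacy classes $\delta$, the function $t_\delta$ is a linear combination of products $t_{\gamma_1}\cdots t_{\gamma_r}$ with
\[r\geq2,\qquad\gamma_i\neq1,\qquad\ell(\gamma_1)+\dots+\ell(\gamma_r)\leq\ell(\delta)+\eps.\]
\end{prop}
\begin{proof}
Otherwise, apply Lemma \ref{lem:rec} to a sequence $\delta_j$ of exceptions. Choose disjoint arcs $J,I$ with $p,q$ in their interiors. Let $\Sigma=\Sigma(J,I)$ and let $C$ be given by Lemma \ref{lem:quasi}. We show that $\delta=\delta_j$ is not an exception for large $j$.

\textbf{1. The geodesic $(p,q)$ is an axis.}

It is the axis of some $\alpha\in\Sigma$. Fix an integer $m\geq\max\{n,nC/\eps\}$. For large $j$, we have $\delta=\alpha^m\beta$ with $\beta\in\Sigma$. Put $f(k)=\ell(\alpha^k\beta)-k\ell(\alpha)$ for $k\geq 0$. We claim that
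\begin{equation}\label{eq:periodic}
f(m-k)\leq f(m)+\eps\qquad(1\leq k\leq n).
\end{equation}
If $\alpha,\beta$ commute, $f$ is constant. If they are parallel, so are $\alpha$ and $\alpha^k\beta$ by \eqref{eq:nielsen}, and $f$ is non-decreasing by (S2).

Suppose that they cross, and let $w=\alpha^k\beta$ with $k\geq1$. Then $w$ crosses $\alpha$. Since $[w\alpha,\alpha^{-1}w]=[w^2,\alpha^{-1}]$, the elements $w\alpha$ and $\alpha^{-1}w$ cross. By (S1), $2\ell(w)\leq\ell(w\alpha)+\ell(\alpha^{-1}w)$. So $f$ is convex, and
\[f(m-k)-f(m)\leq\frac km\big(f(0)-f(m)\big)\leq\frac{kC}m\leq\eps.\]
This proves \eqref{eq:periodic}. By the Cayley--Hamilton theorem and Newton's identities, $t_\delta$ is a linear combination of products $t_{\alpha^{k_1}}\cdots t_{\alpha^{k_i}}t_{\alpha^{m-k}\beta}$ with positive $k_1,\dots,k_i$ of sum $k\in\{1,\dots,n\}$. By \eqref{eq:periodic}, these have the required form.

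\textbf{2. The points $p,q$ have trivial stabilizers.}

Let $N=2^n$. Invariants of $n\times n$ matrices are generated by traces of words of length less than $N$ \cite[Theorem 3.4]{P76}. Taking multilinear parts, we get an identity
\begin{equation}\label{eq:procesi}
\tr(X_1\cdots X_N)=\sum_\sigma c_\sigma\prod_{(i_1\dots i_r)\text{ cycle of }\sigma}\tr(X_{i_1}\cdots X_{i_r}),
\end{equation}
where $\sigma\in\mathfrak S_N$ has at least two cycles. We will cut $\delta$ into $N$ pieces in $M$ different ways, and show that one of them is cheap. Fix an integer $M\geq\max\{2,NC/\eps\}$ and let $T=MN$.

{\em The pieces.} Infinitely many translates of $(p,q)$ are interior to $J\times I$, and no two of them share an endpoint. By the Erd\H{o}s--Szekeres theorem, we can choose $T$ of them, $(p_i,q_i)$, such that both $(p_i)$ and $(q_i)$ are monotone. They are either pairwise disjoint or pairwise crossing. Choose pairwise disjoint arcs $J_i\subset J$ and $I_i\subset I$ with $p_i$ and $q_i$ in their interiors. By Lemma \ref{lem:rec}(2), we can choose $h_1,\dots,h_T$ successively such that $h_i^{-1}(p,q)$ is interior to $J_i\times I_i$ and $h_{i-1}^{-1}h_i\in\Sigma(J_i,I_{i-1})$.

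Cut $\{1,\dots,T\}$ into $M$ blocks of $N$ consecutive integers. On a block $\{a,\dots,b\}$, let $\zeta$ be the cycle $(a\ a{+}1\dots b)$, and put
\[w_i=h_i^{-1}h_{i+1}\quad(a\leq i<b),\qquad w_b=h_b^{-1}\delta h_a.\]
Then $w_a\cdots w_b$ is conjugate to $\delta$. For large $j$, Lemma \ref{lem:rec}(1) gives $w_i\in\Sigma(J_{\zeta(i)},I_i)$ for all $i$. For $\pi\in\mathfrak S_T$, define
\[\Phi(\pi)=\sum_{(i_1\dots i_r)\text{ cycle of }\pi\zeta}\ell(w_{i_1}\cdots w_{i_r}),\]
so that $\Phi(\mathrm{id})=M\ell(\delta)$.

{\em Monotonicity.} Let $\pi$ and $\pi'$ differ by right multiplication by a transposition $(a\ b)$, where now $a<b$ are arbitrary. One of them, say $\pi$, has two cyclic words
\[\alpha\in\Sigma(J_a,I_{\pi(a)}),\qquad\beta\in\Sigma(J_b,I_{\pi(b)})\]
which are replaced in $\pi'$ by the single word $\alpha\beta$. The other words are unchanged. Hence $|\Phi(\pi)-\Phi(\pi')|\leq C$.

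Suppose that the $(p_i,q_i)$ are pairwise disjoint. Then $\alpha,\beta$ are parallel if $\pi(a)<\pi(b)$, and cross otherwise. By (S1) and (S2), the permutation with an inversion at $(a,b)$ has the larger value of $\Phi$. So $\Phi$ is non-decreasing for the Bruhat order. If the $(p_i,q_i)$ pairwise cross, the roles are exchanged and $\Phi$ is non-increasing.

{\em The estimate.} We claim that every $\pi$ preserving the blocks satisfies
\begin{equation}\label{eq:blocks}
\Phi(\pi)\leq M\ell(\delta)+NC.
\end{equation}
In the crossing case, $\Phi(\pi)\leq\Phi(\mathrm{id})$. In the disjoint case, let $\pi_0$ be the product of the $N$ transpositions $(i\ \ T{+}1{-}i)$, $i\leq N$. Since $\Phi(\pi_0)\leq\Phi(\mathrm{id})+NC$, it suffices to check that $\pi\leq\pi_0$. For $k\geq i$, we have
\[\#\{a\leq i:\pi(a)>k\}\leq\min\{i,T-k,N\}\leq\#\{a\leq i:\pi_0(a)>k\}.\]
For $k<i$, we have $\#\{a\leq i:\pi(a)>k\}=i-k+\#\{a>i:\pi(a)\leq k\}$, and the symmetric estimate applies to the last term. This is the criterion for $\pi\leq\pi_0$ \cite[Theorem 2.1.5]{BB05}.

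When $\pi$ preserves the blocks, $\Phi(\pi)$ is a sum of $M$ terms, one for each block, and the restrictions of $\pi\zeta$ to the blocks are arbitrary and independent. Maximize each term. By \eqref{eq:blocks}, on some block every permutation has total length at most $\ell(\delta)+NC/M\leq\ell(\delta)+\eps$. We apply \eqref{eq:procesi} to the $N$ pieces of this block. All the words that occur lie in $\Sigma$, so they are non-trivial.
\end{proof}

\section{Main theorem}
\subsection{Degrees and the Goldman bracket}
A {\em degree} on a $\C$-algebra is a function $v$ with values in $\R\cup\{-\infty\}$ such that
\[v(ab)=v(a)+v(b),\qquad v(a+b)\leq\max\{v(a),v(b)\},\qquad v(\C^*)=0,\qquad v(0)=-\infty.\]
On a field, $-v$ is a valuation. A degree on $L$ is {\em $\eps$-Poisson} if
\[v(\{a,b\})\leq v(a)+v(b)+\eps\quad\text{for all }a,b\in L.\]
Let $\mu\in\cL$ be a fixed multiple of $|\cdot|$ with $\mu(\gamma)\geq2$ for all $\gamma\neq1$.

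\begin{prop}{\sc[Main proposition]}\label{prop:main}
Let $\ell\in\cL$, and let $v_0$ be a degree on $A$ with $v_0(t_\gamma)\leq\ell(\gamma)$ for all $\gamma$. Let $f\in A$ with $v_0(f)>-\infty$, and let $\eps>0$. There is a $3\eps$-Poisson degree $v$ on $L$ such that
\[v(f)\geq v_0(f),\qquad v(t_\gamma)\leq\ell(\gamma)+\eps\mu(\gamma)\quad\text{for all }\gamma.\]
\end{prop}
\begin{proof}
\textbf{1. Finitely many constraints.}
For $\gamma\neq1$, let $W(\gamma)=\ell(\gamma)+\eps\mu(\gamma)-\eps$. Then $W(\gamma)\geq\ell(\gamma)+\eps$. Apply Proposition \ref{prop:decomp} to $\ell+\eps\mu$. Let $\delta_1,\dots,\delta_m$ be the non-trivial exceptional classes, and put $t_i=t_{\delta_i}$. For any other class $\delta\neq1$, the products in the decomposition of $t_\delta$ have $r\geq2$ factors, so
\[W(\gamma_1)+\dots+W(\gamma_r)\leq W(\delta),\qquad W(\gamma_i)<W(\delta).\]
Only finitely many classes have bounded $W$, so we can argue by induction. We find that $t_1,\dots,t_m$ generate $A$, and that a degree with $v(t_i)\leq W(\delta_i)$ for all $i$ satisfies $v(t_\delta)\leq W(\delta)$ for all $\delta\neq1$.

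Choose rational numbers $d_i\in[W(\delta_i)-\eps,W(\delta_i)]$. Then $v_0(t_i)\leq d_i$. By (S1), $W(\alpha\beta)\leq W(\alpha)+W(\beta)+\eps$ when $\alpha,\beta$ cross. So by \eqref{eq:goldman}, every degree with $v(t_i)\leq d_i$ for all $i$ satisfies
\begin{equation}\label{eq:slack}
v(\{t_i,t_j\})\leq W(\delta_i)+W(\delta_j)+\eps\leq d_i+d_j+3\eps.
\end{equation}

\textbf{2. Construction of $v$.}
We use the construction of Rees valuations \cite{Re56}. Let $D$ be a common denominator of the $d_i$, let $u$ be an indeterminate, and put
\[y_i=u^{Dd_i}t_i,\qquad R=\C[u,y_1,\dots,y_m]\subset A[u^{\pm1}].\]
Let $\overline R$ be the integral closure of $R$ in $L(u)$. It is a normal domain of dimension $d+1$, finite over $R$.

Extend $v_0$ to a degree on $A[u^{\pm1}]$ by $v_0(\sum a_ku^k)=\max_k(v_0(a_k)-k/D)$. It is non-positive on $R$, hence on $\overline R\cap A[u^{\pm1}]$. In particular, $u$ is not a unit of $\overline R$. Each of the finitely many height one primes $P\ni u$ of $\overline R$ defines a degree
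\[v_P=-\frac{\operatorname{ord}_P}{D\operatorname{ord}_P(u)}\]
on $L(u)$. It satisfies $v_P(y_i)\leq0$, that is, $v_P(t_i)\leq d_i$.

Suppose that $\max_Pv_P(f)<v_0(f)$. Choose integers $k$ and $e>0$ with $\max_Pv_P(f)\leq k/(De)<v_0(f)$. Then $u^kf^e$ has no pole along any $P$, and it has no other pole because it lies in $R[u^{-1}]$. So $u^kf^e\in\overline R$ and $v_0(u^kf^e)\leq0$, a contradiction. Therefore some $v=v_P$ satisfies $v(f)\geq v_0(f)$. The bound on $v(t_\gamma)$ follows from step 1.

\textbf{3. The bracket.}
Let $O=\overline R_P$, with uniformizer $z$. The domain $\overline R/P$ has dimension $d$ and is finite over the algebra generated by the residues of the $y_i$. After renumbering, the residues of $y_1,\dots,y_d$ form a transcendence basis of the residue field. By Nakayama's lemma, $dz,dy_1,\dots,dy_d$ generate $\Omega_{O/\C}$. Every non-zero $a\in L(u)$ is a unit times a power of $z$, so
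\[\frac{da}a\in O\frac{dz}z+\sum_{i\leq d}O\,dy_i.\]
For $a=u$, the coefficient of $dz/z$ is congruent to $\operatorname{ord}_P(u)\neq0$ modulo $z$, so it is a unit. We may thus replace $dz/z$ by $du/u$ in this formula.

Extend the bracket to $L(u)$ by making $u$ central. For non-zero $a,b\in L$, we obtain
\[\frac{\{a,b\}}{ab}\in\sum_{i,j\leq d}O\,\{y_i,y_j\}.\]
By \eqref{eq:slack}, $v(\{y_i,y_j\})=v(\{t_i,t_j\})-d_i-d_j\leq3\eps$. So $v$ is $3\eps$-Poisson.
\end{proof}

For a Laurent polynomial $P=\sum c_mx^m\neq0$ and $a\in\R^d$, let $P^{\mathrm{trop}}(a)=\max_{c_m\neq0}\langle m,a\rangle$.

\begin{lem}\label{lem:monomial}
Let $v$ be an $\eps$-Poisson degree on $L$, and let $a=(v(x_1),\dots,v(x_d))$. If $P$ has $k$ terms, then
\[P^{\mathrm{trop}}(a)-(k-1)\eps\leq v(P)\leq P^{\mathrm{trop}}(a).\]
\end{lem}
\begin{proof}
The upper bound is clear. The derivations $x_i^{-1}\{x_i,\cdot\}$ raise $v$ by at most $\eps$. Since $(\omega_{ij})$ is invertible, each $E_j=x_j\,\partial/\partial x_j$ is a constant linear combination of them, and has the same property. If $m_j\neq m'_j$, the operator $(E_j-m_j')/(m_j-m_j')$ fixes $x^m$ and kills $x^{m'}$. So any term of $P$ is obtained from $P$ by $k-1$ such operators.
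\end{proof}

\subsection{Proof of the main theorem}
By Newton's identities, the spectral radius $r(X)$ of $X\in\SL_n(\C)$ satisfies
\begin{equation}\label{eq:newton}
\log r(X)=\max_{1\leq k\leq n}\frac1k\log|\tr X^k|+O(1),
\end{equation}
with a constant depending only on $n$.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
The first statement follows from Lemma \ref{lem:hitchin} and from the second with $\ell'=\ell$. We prove the second.

Write $\ell'=\lim\ell_{\rho_j}/s_j$. Along a non-principal ultrafilter, $v_0(f)=\lim s_j^{-1}\log|f(\rho_j)|$ defines a degree on $A$. We have $v_0(t_\gamma)\leq\ell'(\gamma)\leq\ell(\gamma)$, and by \eqref{eq:newton},
\[\ell'(\gamma)=\max_{1\leq k\leq n}v_0(t_{\gamma^k})/k.\]
Let $E\subset\Gamma$ be finite, and let $E_0=\{\gamma\in E:\ell'(\gamma)=\ell(\gamma)\}$. For $\gamma\in E_0$, choose $k_\gamma\leq n$ with $v_0(t_{\gamma^{k_\gamma}})=k_\gamma\ell(\gamma)$. Apply Proposition \ref{prop:main} to $f=\prod_{\gamma\in E_0}t_{\gamma^{k_\gamma}}$. Below, the constants in $O(\eps)$ depend on $E$ but not on $\eps$.

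Each factor of $f$ has degree at most $k_\gamma\ell(\gamma)+O(\eps)$, while $v(f)\geq\sum k_\gamma\ell(\gamma)$. So each factor has degree $k_\gamma\ell(\gamma)+O(\eps)$. Hence
\begin{equation}\label{eq:tight}
\max_{1\leq k\leq n}v(t_{\gamma^k})/k\leq\ell(\gamma)+O(\eps)\ \text{ on }E,\quad\text{with equality up to $O(\eps)$ on }E_0.
\end{equation}
The group $\operatorname{Gal}(L/\cK)$ preserves the bracket. By Lemma \ref{lem:galois}, after composing $v$ with one of its elements, we may assume that $v(\lambda_1)\geq\dots\geq v(\lambda_n)$. Then $a=(v(x_i))_i$ satisfies $\langle m_k,a\rangle\geq0$ for all $k$. For any $a_0\in\mathcal C$, Theorem \ref{thm:coor} gives representations $\rho_s\in\Hit_n$, $s\geq0$, with
\[\log x(\rho_s)=a_0+sa.\]

By Lemma \ref{lem:rational}, $t_\delta^n=P_\delta/Q_\delta$ for non-zero Laurent polynomials that do not depend on $\eps$. Choose $a_0$ so that, for each of these countably many polynomials, the sum of the terms maximizing $\langle m,a\rangle$ does not vanish at $x=e^{a_0}$. Then
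\[\lim_{s\to\infty}\frac1s\log|t_\delta(\rho_s)|=\frac1n\big(P_\delta^{\mathrm{trop}}(a)-Q_\delta^{\mathrm{trop}}(a)\big).\]
By Lemma \ref{lem:monomial}, this is $v(t_\delta)+O(\eps)$ for each of the finitely many $\delta=\gamma^k$ with $\gamma\in E$ and $k\leq n$. By \eqref{eq:newton}, $\ell_{\rho_s}/s$ converges pointwise to an element of $\Lambda_n^+$. By \eqref{eq:tight}, this element is at most $\ell+O(\eps)$ on $E$, and equals $\ell+O(\eps)$ on $E_0$.

Let $E$ exhaust $\Gamma$, and choose $\eps$ each time so that the errors tend to $0$. A subsequence of the resulting functions converges pointwise. Its limit is the required $\ell''\in\Lambda_n^+$.
\end{proof}

\section{From rank $n$ to all ranks}
We first touch a length function from below by a homomorphism defined on a finite cover.

\begin{lem}\label{lem:calib}
Let $\ell\in\cL$ with $\ell\geq\eps|\cdot|$ for some $\eps>0$, and let $\gamma\neq1$. There are a finite index subgroup $\Gamma'\ni\gamma$ and a homomorphism $\varphi:\Gamma'\to\R$ with $\varphi\leq\ell$ on $\Gamma'$ and $\varphi(\gamma)=\ell(\gamma)$.
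\end{lem}
\begin{proof}
We extend $\ell$ additively to oriented multicurves. Call $\delta$ {\em short} if $\ell(\delta)\leq\ell(\gamma)$. Short elements have hyperbolic length at most $R=\ell(\gamma)/\eps$.

{\em The cover.} Choose $\eta$ crossing $\gamma$, and let $H_m=\langle\gamma,\eta^m\rangle$. It is free of rank two, and $Y=\Hyp/H_m$ is a one-holed torus because $\tr[\gamma,\eta^m]<2$ \cite{G09}. So $\gamma$ and $\eta^m$ have algebraic intersection $\pm1$ in $Y$. An element of $H_m$ that is not conjugate in $H_m$ to a power of $\gamma$ has cyclically reduced length at least $m$ in $H_1$. The group $H_1$ has finitely many short conjugacy classes. Hence, for large $m$, every short element of $H_m$ is conjugate in $H_m$ to a power of $\gamma$.

By Scott's theorem \cite{Sc78}, any compact subset of $Y$ embeds in a finite cover $S'=\Hyp/\Gamma'$ with $\Gamma'\supset H_m$. Apply this to a subsurface containing the geodesic $\gamma$ and the $R$-neighborhood of the geodesic $\eta^m$. Let $\psi$ be the algebraic intersection with $\eta^m$ in $S'$, signed so that $\psi(\gamma)=1$. A short closed geodesic of $S'$ that meets $\eta^m$ lifts to $Y$, so it is a power of $\gamma$.

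It follows that a multicurve $Z$ homologous to $\gamma$ in $S'$ satisfies $\ell(Z)\geq\ell(\gamma)$. Indeed, some component has $\psi>0$, and this component is either not short or a positive power of $\gamma$.

{\em Multiples of $\gamma$.} Let $Z$ be homologous to $k\gamma$, with $k\geq1$. Represent it by primitive closed geodesics, repeated if necessary. If there is a transverse crossing, smooth it, respecting orientations. This preserves the homology class and strictly decreases the hyperbolic length.

It does not increase $\ell$. For two different components, this is (S1). A self-crossing cuts a component $\alpha\beta$ into $\alpha$ and $\beta$, with $|\alpha|+|\beta|<|\alpha\beta|$ and $|\alpha\beta^{-1}|<|\alpha\beta|$. By \eqref{eq:hyp}, $\alpha$ and $\beta$ are parallel, and (S2) applies.

After finitely many steps, we can push the components apart and obtain an embedded multicurve. As in \cite{T86}, it splits into $k$ multicurves homologous to $\gamma$. Indeed, it is a regular fiber of a map to the circle whose class is divisible by $k$, and this map lifts to the $k$-fold cover of the circle. Hence $\ell(Z)\geq k\ell(\gamma)$.

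{\em The homomorphism.} The function $a\mapsto\inf\{\ell(Z)/k:k\geq 1,\ [Z]=ka\}$ is non-negative and sublinear on $H_1(S',\mathbb Q)$. We have shown that its value at $[\gamma]$ is $\ell(\gamma)$. The Hahn--Banach theorem provides $\varphi$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:all}}]
Clearly (3) implies (2), and (2) implies (1) by Lemma \ref{lem:hitchin}. Assume (1). By Proposition \ref{prop:unif} and a diagonal argument, it suffices to prove the following. If $\ell\geq\eps|\cdot|$ and $E\subset\Gamma\setminus\{1\}$ is finite, then for all large $n$ some element of $\Lambda_n^+$ agrees with $\ell$ on $E$.

For $\gamma\in E$, take $\Gamma'$ and $\varphi$ from Lemma \ref{lem:calib}, and induce the character $e^{s\varphi}$ from $\Gamma'$ to $\Gamma$. The eigenvalues of $\delta$ in the induced representation have moduli $\exp(s\varphi(h^{-1}\delta^kh)/k)$, where $h\in\Gamma$ and $k\geq1$ is minimal with $h^{-1}\delta^kh\in\Gamma'$. They are at most $e^{s\ell(\delta)}$, and this value is attained for $\delta=\gamma$.

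Take the direct sum over $\gamma\in E$. Its determinant is a sign character times $e^{s\chi}$, where $\chi:\Gamma\to\R$ is a homomorphism. Add this sign character and $N$ copies of $e^{-s\chi/N}$. For all large $N$, we have $|\chi|/N\leq\eps|\cdot|\leq\ell$. So for all large $n$ we obtain representations $\sigma_s:\Gamma\to\SL_n(\R)$ for which $\ell'=\ell_{\sigma_s}/s$ is independent of $s>0$, is at most $\ell$, and equals $\ell$ on $E$. Then $\ell'\in\Lambda_n$, and Theorem \ref{thm:main} applies.
\end{proof}

\section{From length functions to cross ratios}
We prove Theorem \ref{thm:cr} in two parts.

\begin{prop}
If a cross ratio $B$ is a pointwise limit of $B_{\rho_j}/s_j$, with $\rho_j$ Hitchin and $s_j>0$, then it has a non-negative potential. Conversely, if it has one, it is a locally uniform limit of this form.
\end{prop}
\begin{proof}
For $\gamma\neq1$ and $y\neq\gamma^\pm$, the period formula of \cite{L07} gives
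\[0\leq\ell_\rho(\gamma)\leq\ell_\rho(\gamma)+\ell_\rho(\gamma^{-1})=|B_\rho(\gamma^-,\gamma y,\gamma^+,y)|.\]
So if $B_{\rho_j}/s_j\to B$, a subsequence of $\ell_{\rho_j}/s_j$ converges pointwise. By Lemma \ref{lem:hitchin}, the limit is a non-negative potential of $B$.

Conversely, a non-negative potential is a length function. By Theorem \ref{thm:all}, it is a limit of functions $\ell_{\rho_j}/s_j$. Hence $B_{\rho_j}/s_j\to B$ at every quadruple $Q(\alpha,\beta)$. These quadruples are dense, because axes are dense among geodesics and $Q(\alpha^m,\beta^m)\to(\beta^+,\alpha^-,\alpha^+,\beta^-)$. By Definition \ref{defn:cr}, on a product of four disjoint arcs every cross ratio is monotone in each variable, in the same direction as $\log|b_0|$. Since $B$ is continuous, convergence on a dense set implies locally uniform convergence.
\end{proof}

The example below is an exact Anosov magnetic flow with a null-homologous orbit of negative action. Flows of this kind go back to Paternain and Paternain \cite{PP97}.

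\begin{prop}
There is a locally H\"older cross ratio with no non-negative potential.
\end{prop}
\begin{proof}
Choose the hyperbolic metric so that a separating simple closed geodesic $c$ is very short. Each of its sides $S_1,S_2$ has area at least $2\pi$, and the $2$-neighborhood of $c$ is a collar of small area. So there is a smooth function $f$, vanishing near $c$, with
\[\int_{S_1}f=1=-\int_{S_2}f,\qquad|f|\leq\tfrac14,\qquad|df|\leq\tfrac14.\]
Let $\theta$ be a primitive of $f\cdot\mathrm{area}$, and orient $c$ so that $\int_c\theta=-1$. Let $\nu$ be the sum of the Liouville form of $T^1S$ and the pull-back of $\theta$. The kernel of $d\nu$ is tangent to the magnetic flow of $f$, and $c$ is a closed orbit of this flow.

A magnetic flow on a hyperbolic surface is Anosov when $f^2+|df|<1$ \cite{Go97,BP02}. This holds for all $\tau f$ with $0\leq\tau\leq1$. By structural stability, our flow is orbit equivalent to the geodesic flow by a bi-H\"older homeomorphism homotopic to the identity, and its weak foliations are $C^1$; see \cite{KH95}. In $T^1\Hyp$, the weak stable and weak unstable leaves are therefore planes $W^s(x)$ and $W^u(y)$ indexed by $\partial\Gamma$. For $x\neq y$, they meet in one orbit.

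The form $d\nu$ vanishes on these leaves. Write $\nu=du_x$ on $W^s(x)$ and $\nu=du'_y$ on $W^u(y)$. The difference $u'_y-u_x$ is a constant $G(y,x)$ on the common orbit. Define
\[B(x,y,z,t)=G(y,x)+G(t,z)-G(y,z)-G(t,x).\]
This is the integral of $\nu$ over a closed path made of four arcs in the four leaves. So it does not depend on the primitives, and it is $\Gamma$-invariant and locally H\"older. The two additivity rules are clear.

Let $\ell(\gamma)$ be the integral of $\nu$ over the closed orbit in the class $\gamma$. It is a stable function. The constants $\sigma(\gamma,x)=u_{\gamma x}\circ\gamma-u_x$ form a cocycle with $\sigma(\gamma,\gamma^+)=\ell(\gamma)$, and
\[G(\gamma^-,\gamma x)=G(\gamma^-,x)+\ell(\gamma)-\sigma(\gamma,x).\]
Add this identity for $(\beta,(\alpha\beta)^+)$ to the same identity for $(\alpha,(\beta\alpha)^+)$. We get $B(Q(\alpha,\beta))=\ell(\alpha\beta)-\ell(\alpha)-\ell(\beta)$.

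When $b_0>0$ and $b_0\neq1$, the closed path bounds a rectangle in the space of orbits, on which $d\nu$ induces an area form. By Stokes' theorem, $B\neq0$ there. This holds for each $\tau$, so the sign is the same as for $\tau=0$, where $B=2\log|b_0|$. Thus $B$ is a cross ratio with potential $\ell$.

The difference of two potentials of $B$ is additive on non-commuting pairs. It is then a homomorphism, as one sees by multiplying a commuting pair by an element outside its centralizer. Since $c$ is null-homologous, every potential takes the value $\ell(c)=|c|-1<0$ at $c$.
\end{proof}

\end{document}
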